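\documentclass[a4paper,11pt]{article}
\usepackage{amssymb, amsfonts, amsmath, amsthm, mathrsfs}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}

\title{Boundedness of global solutions and finite time blowup for the three-dimensional Zakharov system with radial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study radial solutions of arbitrary mass and energy to the three-dimensional Zakharov system, and prove that every global solution is bounded in the energy space. After unit time, the bound depends only on the conserved quantities. We also show that finite time blowup is stable under radial perturbations, and that the unbounded solutions in the known classifications below and slightly above the ground state energy blow up in finite time.
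\end{abstract}

\section{Introduction}\label{sec:intro}

We study the Zakharov system \cite{Zakharov} on $\R^{3}\times\R$:
\begin{equation}\label{Z}\tag{Z}
i\partial_{t}u+\Delta u=nu,
\qquad
\partial_{t}n+\nabla\cdot v=0,
\qquad
\partial_{t}v+\nabla(n+|u|^{2})=0,
\end{equation}
where $u$ is complex-valued, $n$ is real-valued and $v$ is a real curl-free vector field. The last two equations give $\partial_{t}^{2}n-\Delta n=\Delta|u|^{2}$; the speed of sound has been scaled to $1$. The mass and the Hamiltonian of $\Psi=(u,n,v)$ are
\begin{equation}\label{eq:MH}
\cM(\Psi):=\|u\|_{L^{2}}^{2},
\qquad
\cH(\Psi):=\cD(\Psi)+\frac{1}{2}\cA(\Psi)+\int_{\R^{3}}n|u|^{2}\,dx,
\end{equation}
where
\begin{equation}\label{eq:DA}
\cD(\Psi):=\|\nabla u\|_{L^{2}}^{2},
\qquad
\cA(\Psi):=\|n\|_{L^{2}}^{2}+\|v\|_{L^{2}}^{2}.
\end{equation}
We work in the radial energy space
\begin{equation}\label{eq:X}
\cX:=\Big\{(u,n,v)\in H^{1}\times L^{2}\times L^{2}\colon u \text{ and } n \text{ are radial},\ v(x)=\mathsf{v}(|x|)\frac{x}{|x|}\Big\},
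\end{equation}
with the norm given by $\|\Psi\|_{\cX}^{2}:=\cM(\Psi)+\cD(\Psi)+\cA(\Psi)$.

Each datum $\Psi(0)\in\cX$ generates a unique solution on a maximal interval $I_{\max}=(T_{\min},T_{\max})$, along which $\cM$ and $\cH$ are constant (see Proposition \ref{prop:local}). We call it a radial solution. Writing $v=-\nabla\phi$, one has formally the virial identity of \cite{GNW}:
\begin{equation}\label{eq:virial}
\frac{d}{dt}\int_{\R^{3}}\big\{n(x\cdot\nabla\phi+\phi)-\Im(\overline{u}\,x\cdot\nabla u)\big\}\,dx
=\frac{1}{2}\cA(\Psi(t))-2\cH(\Psi).
\end{equation}

Let $Q\in H^{1}(\R^{3})$ be the positive radial solution of $-\Delta Q+Q=Q^{3}$, and put $q:=\|Q\|_{L^{2}}^{2}$. The ground state $\mathbf{Q}:=(Q,-Q^{2},0)$ generates a standing wave of \eqref{Z} with the orbit $\mathscr{O}(\mathbf{Q}):=\{(e^{i\theta}Q,-Q^{2},0)\colon\theta\in\R\}$. The Pohozaev identities give
\begin{equation}\label{eq:Q}
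\cM(\mathbf{Q})=\cH(\mathbf{Q})=q,\qquad \cD(\mathbf{Q})=3q,\qquad \cA(\mathbf{Q})=\|Q\|_{L^{4}}^{4}=4q .
\end{equation}

The conserved quantities do not control the norm of $\cX$. A solution could therefore ``grow up'', that is, exist for all $t\ge0$ and be unbounded in $\cX$. Since the work of Merle \cite{Merle}, virial arguments for \eqref{Z} have left this possibility open, and only recently has it been excluded for negative energy \cite{Liu}. The purpose of this paper is to exclude it for all radial solutions. The main theorem reads as follows.

\begin{theorem}\label{thm:main}
For any $\Lambda\ge1$, there exists $C(\Lambda)>0$ such that every radial solution $\Psi$ to \eqref{Z} with
\begin{equation}\label{eq:Lambda}
\cM(\Psi)<\Lambda,\qquad \cH(\Psi)<\Lambda
\end{equation}
satisfies
\begin{equation}\label{eq:universal}
\|\Psi(t)\|_{\cX}\le
\exp\Big(C(\Lambda)\Big\{1+\frac{1}{(t-T_{\min})^{3}}+\frac{1}{(T_{\max}-t)^{3}}\Big\}\Big)
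\end{equation}
for all $t\in I_{\max}$, where $1/\infty:=0$. Furthermore, the following hold:
\\
{\rm (i)} Each such solution obeys either
\begin{equation}\label{eq:global}
T_{\max}=\infty\quad\text{and}\quad \sup_{t\ge1}\|\Psi(t)\|_{\cX}\le e^{2C(\Lambda)},
\end{equation}
or
\begin{equation}\label{eq:blowup}
T_{\max}<\infty\quad\text{and}\quad \int_{0}^{T_{\max}}\|\nabla u(t)\|_{L^{2}}^{2}\,dt=\infty .
\end{equation}
In particular, no radial solution grows up.
\\
{\rm (ii)} The map $\Psi(0)\mapsto T_{\max}$ is continuous from $\cX$ to $(0,\infty]$. In particular, the data which blow up in a finite positive time form an open subset of $\cX$.
\\
The corresponding statements hold backward in time.
\end{theorem}

As a consequence, we determine the blowup side of the dynamics below and slightly above the ground state.

\begin{theorem}\label{thm:dynamics}
{\rm (i)} A radial solution with
\begin{equation}\label{eq:below}
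\cM(\Psi)\cH(\Psi)<q^{2},\qquad \cM(\Psi)\cA(\Psi(0))>4q^{2}
\end{equation}
blows up in finite time in both time directions. This applies to every non-zero radial solution with $\cH(\Psi)\le0$.
\\
{\rm (ii)} There exists $\varepsilon_{*}>0$ such that, in each time direction, every radial solution with
\begin{equation}\label{eq:above}
\cM(\Psi)+\cH(\Psi)<\cM(\mathbf{Q})+\cH(\mathbf{Q})+\varepsilon_{*}
\end{equation}
scatters, is trapped by $\mathscr{O}(\mathbf{Q})$, or blows up in finite time. All nine combinations occur.
\end{theorem}

Here, a solution ``scatters'' forward in time if $T_{\max}=\infty$ and it approaches, in $\cX$, a solution of the free Schr\"odinger and wave equations. It is ``trapped'' if $T_{\max}=\infty$ and it lies in a small neighborhood of $\mathscr{O}(\mathbf{Q})$ for all large times.

\begin{remark}
{\rm (1)} Theorem \ref{thm:main} and part {\rm (i)} of Theorem \ref{thm:dynamics} use nothing about \eqref{Z} beyond the local theory. Part {\rm (ii)} of Theorem \ref{thm:dynamics} also uses the classification in the preprint \cite{GN}, quoted in Theorem \ref{thm:known} below.
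\\
{\rm (2)} Radial symmetry is essential in Section \ref{sec:virial} and Appendix \ref{sec:endpoint}, and we have no result without it. We do not claim that the rate in \eqref{eq:universal} is optimal.
\end{remark}

Let us compare these theorems with what is known. Merle \cite{Merle} proved that radial solutions of negative energy in two and three dimensions blow up in finite or infinite time. Solutions blowing up in finite time were constructed by Glangetas and Merle \cite{GM} in two dimensions, by Krieger and Schmid \cite{KS} in four dimensions, and very recently by Yin \cite{Yin} in three dimensions. For positive energy in three dimensions, the following classifications are due to Guo, Nakanishi and Wang, and to Guo and Nakanishi. We state them in our normalization.

\begin{theorem}[Theorem 1.1 in \cite{GNW}; Theorems 1.1 and 1.2 in \cite{GN}]\label{thm:known}
Let $\Psi$ be a radial solution to \eqref{Z}.
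\\
{\rm (i)} Assume $\cM(\Psi)\cH(\Psi)<q^{2}$. If $\|\nabla u(0)\|_{L^{2}}^{2}\ge\frac{3}{4}\|u(0)\|_{L^{4}}^{4}$, then $\Psi$ scatters in both time directions. Otherwise, $\Psi$ is unbounded in $\cX$ on both $[0,T_{\max})$ and $(T_{\min},0]$.
\\
{\rm (ii)} There exists $\varepsilon_{*}>0$ such that under \eqref{eq:above}, in each time direction, $\Psi$ scatters, is trapped by $\mathscr{O}(\mathbf{Q})$, or is unbounded in $\cX$. All nine combinations occur.
\end{theorem}

Neither paper decides whether the unbounded solutions have a finite lifespan. The best result in this direction is that of Liu \cite{Liu}: in two and three dimensions, radial solutions with negative energy and data in $H^{2}\times H^{1}\times H^{1}$ blow up in finite time. Its three-dimensional part is contained in Theorem \ref{thm:dynamics}, which also covers the unbounded solutions of positive energy in Theorem \ref{thm:known}. The set of unbounded solutions is shown in \cite{GN} to be open under the restriction \eqref{eq:above}. To our knowledge, neither boundedness of global solutions nor stability of blowup was known at general energies.

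Our argument resembles the proof of the one-pass theorem by Akahori, Ibrahim, Kikuchi and Nawa \cite{AIKN}, which builds on Nakanishi and Schlag \cite{NS}. They integrate a virial identity with the bounded weight $\ell|x|/(\ell+|x|)$ along a solution which leaves the ground state and returns to it. Radial Sobolev inequalities absorb the errors into the terms produced by the weight, and an ejection lemma shows that the excursion costs more than the boundary values of the virial can supply. We consider excursions toward infinity in $\cX$. There are three steps.

First, a flatter weight of the same kind localizes \eqref{eq:virial} with errors bounded by the mass alone, even if the radius $\ell$ moves at a subsonic speed. Second, the rescaled virial acts as an unstable mode: once it exceeds a fixed level, it is ejected as $\ell$ shrinks, and the solution blows up. This bounds the boundary values, and hence the time averages of $\cA$ and $\cD$. Third, we show that an excursion which multiplies $1+\cA$ by a large factor $L$ costs at least $c\log L$ in $\int\cD\,dt$.

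The third step, which passes from averages to pointwise bounds, is the main new ingredient. It is a critical estimate. Indeed, $\int\cD\,dt$ is invariant under the scaling $(u,n,v)\mapsto(\lambda u,\lambda^{2}n,\lambda^{2}v)(\lambda x,\lambda t)$, which preserves \eqref{Z} when $i\partial_{t}u$ is dropped. For the cubic Schr\"odinger equation, the same integral scales like the mass, and our argument does not apply.

Several ideas are borrowed. The absorption of errors goes back to Ogawa and Tsutsumi \cite{OT}, and a radius adapted to the remaining lifespan appears in Merle, Rapha\"el and Szeftel \cite{MRS}. Localized virial identities for \eqref{Z} are used in \cite{Merle,GNW,GN,Liu}, and we claim no novelty for the fact that they yield finite time blowup at negative energy. Cazenave \cite{Cazenave} obtained uniform bounds for global solutions of Klein--Gordon equations, and Quittner \cite{Quittner} derived continuity of the blowup time from a priori bounds for parabolic equations. Iterating an estimate on the increment of the wave norm is an idea of Colliander, Holmer and Tzirakis \cite{CHT}.

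The sections are arranged in the following way. Section \ref{sec:basic} contains the local theory and a variational lemma. In Section \ref{sec:main}, we derive Theorems \ref{thm:main} and \ref{thm:dynamics} from two estimates, Theorems \ref{thm:average} and \ref{thm:growth}. Sections \ref{sec:virial} and \ref{sec:ejection} give the localized virial inequality and the ejection lemma. The two estimates are then proved in Sections \ref{sec:average} and \ref{sec:growth}. Appendix \ref{sec:endpoint} proves the endpoint inequality needed in Section \ref{sec:growth}.

\medskip
\noindent
{\bf Notation}.
\\
{\rm (i)} For a given solution, we abbreviate $\cA(\Psi(t))$, $\cD(\Psi(t))$, $\cM(\Psi)$ and $\cH(\Psi)$ to $\cA(t)$, $\cD(t)$, $\cM$ and $\cH$.
\\
{\rm (ii)} The relation $a\lesssim b$ means $a\le Cb$ with an absolute constant $C$. In $a\lesssim_{\Lambda}b$, the constant may depend on $\Lambda$.
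\\
{\rm (iii)} A radial function is also regarded as a function of $r=|x|$. Integrals in $r$ without limits are taken over $(0,\infty)$.
\\
{\rm (iv)} We write $L_{t}^{2}L_{x}^{p}(J):=L^{2}(J,L^{p}(\R^{3}))$, and omit $J$ when $J=\R$.

\section{Basic properties of solutions}\label{sec:basic}

The local theory in the energy space is due to Bourgain and Colliander \cite{BC}; see also \cite{GTV,Sanwal}, and \cite{MN} for uniqueness. It is often formulated for the unknown $n+i|\nabla|^{-1}\nabla\cdot v$, whose Sobolev norms equal those of $(n,v)$. We use it in the following form.

\begin{proposition}\label{prop:local}
{\rm (i)} For any datum $\Psi(0)\in\cX$, the system \eqref{Z} has a unique maximal solution $\Psi\in C(I_{\max},\cX)$, and $\cM$ and $\cH$ are conserved. If $T_{\max}<\infty$, then $\|\Psi(t)\|_{\cX}\to\infty$ as $t\uparrow T_{\max}$.
\\
{\rm (ii)} Let $\Psi_{k}(0)\to\Psi(0)$ in $\cX$, and let $J\subset I_{\max}(\Psi)$ be a compact interval. Then $J\subset I_{\max}(\Psi_{k})$ for large $k$, and $\Psi_{k}\to\Psi$ in $C(J,\cX)$.
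\\
{\rm (iii)} If the components of $\Psi(0)$ belong to $H^{m}$ for all $m$, then those of $\Psi$ belong to $C^{1}(I_{\max},H^{m})$ for all $m$.
\end{proposition}

We call the solutions in {\rm (iii)} smooth. By {\rm (ii)} and mollification of the data, a radial solution satisfying \eqref{eq:Lambda} is, on each compact subinterval of $I_{\max}$, a uniform limit in $\cX$ of smooth radial solutions satisfying \eqref{eq:Lambda}. We also note that \eqref{Z} is invariant under the time reversal
\begin{equation}\label{eq:reversal}
(u,n,v)(t)\mapsto(\overline{u},n,-v)(-t).
\end{equation}

\begin{lemma}\label{lem:var}
For any element of $\cX$, we have
\begin{align}
\label{eq:var1}
&\cD\le2\cH+\frac{\cM\cA^{2}}{q^{2}},
\\
\label{eq:var2}
&\Big(\frac{\cM\cA}{4q^{2}}-1\Big)^{2}\ge1-\frac{\cM\cH}{q^{2}}.
\end{align}
In particular, \eqref{eq:Lambda} implies
\begin{equation}\label{eq:control}
\sqrt{\cM\cD}+\|\Psi\|_{\cX}\lesssim_{\Lambda}1+\cA .
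\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:var}]
The function $Q$ optimizes the Gagliardo--Nirenberg inequality \cite{Weinstein}. By \eqref{eq:Q}, this inequality reads $\|u\|_{L^{4}}^{8}\le\frac{16}{27q^{2}}\cM\cD^{3}$. The inequality of arithmetic and geometric means then gives, for any $\lambda>0$,
\[
\Big|\int_{\R^{3}}n|u|^{2}\,dx\Big|
\le\Big(\frac{16}{27q^{2}}\cM\cA^{2}\cD^{3}\Big)^{\frac14}
\le\lambda\cD+\frac{\cM\cA^{2}}{16q^{2}\lambda^{3}}.
\]
Hence
\[
\cH\ge(1-\lambda)\cD+\frac{1}{2}\cA-\frac{\cM\cA^{2}}{16q^{2}\lambda^{3}}.
\]
The choice $\lambda=\frac12$ gives \eqref{eq:var1}, and therefore \eqref{eq:control}. Taking $\lambda=1$ and multiplying by $\cM/q^{2}$, we obtain \eqref{eq:var2}.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:dynamics}}\label{sec:main}

Both theorems rest on two estimates. The first one concerns time averages, and is proved in Section \ref{sec:average}.

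\begin{theorem}\label{thm:average}
Let $\Psi$ be a radial solution satisfying \eqref{eq:Lambda}.
\\
{\rm (i)} If $0<\delta\le1$ and $[t_{0}-3\delta,t_{0}+3\delta]\subset I_{\max}$, then
\begin{equation}\label{eq:average}
\int_{t_{0}-\delta}^{t_{0}+\delta}\{\cA(t)+\cD(t)\}\,dt\lesssim_{\Lambda}\delta^{-3}.
\end{equation}
{\rm (ii)} If $T_{\max}=\infty$ and $\Psi$ is bounded in $\cX$ on $[0,\infty)$, then
\begin{equation}\label{eq:longaverage}
\limsup_{T\to\infty}\frac{1}{T}\int_{0}^{T}\cA(t)\,dt\le4\cH .
\end{equation}
\end{theorem}

The second one limits the growth of the acoustic energy, and is proved in Section \ref{sec:growth}.

\begin{theorem}\label{thm:growth}
For any $\Lambda\ge1$, there exists $C_{*}(\Lambda)>0$ such that every radial solution satisfying \eqref{eq:Lambda} obeys
\begin{equation}\label{eq:growth}
1+\cA(t)\le4\{1+\cA(s)\}\exp\Big(C_{*}(\Lambda)\Big|\int_{s}^{t}\cD(t')\,dt'\Big|\Big)
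\end{equation}
for all $s,t\in I_{\max}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t\in I_{\max}$, and put
\[
\delta:=\min\Big\{1,\ \frac{t-T_{\min}}{4},\ \frac{T_{\max}-t}{4}\Big\}.
\]
By \eqref{eq:average} with $t_{0}=t$, there exists $s\in[t-\delta,t+\delta]$ such that $\cA(s)\lesssim_{\Lambda}\delta^{-4}$. Moreover, the integral of $\cD$ between $s$ and $t$ is $\lesssim_{\Lambda}\delta^{-3}$. Hence \eqref{eq:growth} and \eqref{eq:control} give
\[
\|\Psi(t)\|_{\cX}\le C\delta^{-4}\exp(C\delta^{-3})
\]
with $C$ depending only on $\Lambda$. This proves \eqref{eq:universal}.

Next, we prove {\rm (i)}. If $T_{\max}=\infty$, then \eqref{eq:global} follows from \eqref{eq:universal} and $T_{\min}<0$. If $T_{\max}<\infty$ and the integral in \eqref{eq:blowup} were finite, then \eqref{eq:growth} and \eqref{eq:control} would bound $\Psi$ on $[0,T_{\max})$. This contradicts {\rm (i)} of Proposition \ref{prop:local}.

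Finally, we prove {\rm (ii)}. Lower semicontinuity of $T_{\max}$ is contained in {\rm (ii)} of Proposition \ref{prop:local}. Suppose that upper semicontinuity fails. Then there are solutions $\Psi$, $\Psi_{k}$ and a number $\sigma>0$ such that
\[
\Psi_{k}(0)\to\Psi(0)\ \text{ in }\cX,\qquad T:=T_{\max}(\Psi)<\infty,\qquad T_{\max}(\Psi_{k})\ge T+\sigma .
\]
All the $\Psi_{k}$ satisfy \eqref{eq:Lambda} with a common $\Lambda$. By \eqref{eq:universal}, they are uniformly bounded in $\cX$ on $[\frac{T}{2},T]$. Since $\Psi_{k}(t)\to\Psi(t)$ for each $t\in[\frac{T}{2},T)$, the solution $\Psi$ is bounded on $[\frac{T}{2},T)$. This again contradicts {\rm (i)} of Proposition \ref{prop:local}. The backward statements follow from \eqref{eq:reversal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dynamics}]
Put $\rho(t):=\cM\cA(t)/(4q^{2})$, and assume \eqref{eq:below}. Then $\cM>0$ and $\rho(0)>1$. By \eqref{eq:var2}, the continuous function $\rho$ never equals $1$. Hence $\cA(t)>4q^{2}/\cM$ on $I_{\max}$. If $T_{\max}=\infty$, then $\Psi$ is bounded on $[0,\infty)$ by Theorem \ref{thm:main}, and \eqref{eq:longaverage} gives $q^{2}\le\cM\cH$. This contradicts \eqref{eq:below}. Thus $T_{\max}<\infty$, and $T_{\min}>-\infty$ by \eqref{eq:reversal}.

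Now let $\Psi\ne0$ and $\cH\le0$. If $\cM=0$ or $\cA(0)=0$, then the cubic term in \eqref{eq:MH} vanishes at $t=0$, so that $\cH>0$. Hence $\rho(0)>0$. Since \eqref{eq:var2} gives $|\rho(0)-1|\ge1$, we have $\rho(0)\ge2$, and \eqref{eq:below} holds. This proves {\rm (i)}.

By Theorem \ref{thm:main}, a radial solution which is unbounded in one time direction has a finite lifespan in that direction. Hence {\rm (ii)} follows from {\rm (ii)} of Theorem \ref{thm:known}.
\end{proof}

\section{Localized virial inequality}\label{sec:virial}

In this section, we localize \eqref{eq:virial} without assuming any bound on the solution.

\subsection{Reduction to the half-line}

For $\Psi\in\cX$, put $\phi(r):=\int_{r}^{\infty}\mathsf{v}(r')\,dr'$. Then $\phi\in\dot{H}^{1}(\R^{3})$ and $v=-\nabla\phi$. We define
\begin{equation}\label{eq:UNW}
U:=\sqrt{4\pi}\,ru,\qquad N:=\sqrt{4\pi}\,rn,\qquad W:=\sqrt{4\pi}\,\partial_{r}(r\phi).
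\end{equation}
Every radial $f\in\dot{H}^{1}(\R^{3})$ satisfies $4\pi\int|\partial_{r}(rf)|^{2}\,dr=\|\nabla f\|_{L^{2}}^{2}$. Therefore
\begin{equation}\label{eq:halfline}
\begin{aligned}
&\int|U|^{2}\,dr=\cM,
&&\int|\partial_{r}U|^{2}\,dr=\cD,
\\
&\int(N^{2}+W^{2})\,dr=\cA,\qquad
&&\int n|U|^{2}\,dr=\cH-\cD-\frac{1}{2}\cA .
\end{aligned}
\end{equation}
We introduce the density of inward momentum
\begin{equation}\label{eq:P}
P:=NW-\Im(\overline{U}\partial_{r}U).
\end{equation}

\begin{lemma}\label{lem:momentum}
For any smooth radial solution,
\begin{equation}\label{eq:momentum}
\partial_{t}P
=\partial_{r}\Big\{2|\partial_{r}U|^{2}+\frac{N^{2}+W^{2}}{2}+n|U|^{2}-\frac{1}{2}\partial_{r}^{2}|U|^{2}\Big\}-\frac{n|U|^{2}}{r}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:momentum}]
We have $\partial_{t}n=\Delta\phi$ and $\partial_{t}\phi=n+|u|^{2}$. Since $r\Delta f=\partial_{r}^{2}(rf)$ for radial $f$, the functions $U$, $N$ and $W$ belong to $C^{1}(I_{\max},H^{m}(0,\infty))$ for all $m$, and solve
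\[
i\partial_{t}U+\partial_{r}^{2}U=nU,\qquad
\partial_{t}N=\partial_{r}W,\qquad
\partial_{t}W=\partial_{r}\Big(N+\frac{|U|^{2}}{\sqrt{4\pi}\,r}\Big).
\]
The first equation gives
\[
-\partial_{t}\Im(\overline{U}\partial_{r}U)
=\partial_{r}\Big\{2|\partial_{r}U|^{2}-\frac{1}{2}\partial_{r}^{2}|U|^{2}\Big\}+|U|^{2}\partial_{r}n,
\]
and the other two give
\[
\partial_{t}(NW)=\partial_{r}\frac{N^{2}+W^{2}}{2}+n\,\partial_{r}|U|^{2}-\frac{n|U|^{2}}{r}.
\]
The sum of these identities is \eqref{eq:momentum}.
\end{proof}

\subsection{A bounded weight with a moving radius}

We use the weight
\begin{equation}\label{eq:chi}
\chi(s):=\frac{s}{(1+s^{4})^{1/4}},\qquad s\ge0 .
\end{equation}
It is increasing, $0\le\chi(s)\le\min\{1,s\}$, and $c_{0}:=\frac12\sup|\chi'''|$ is finite. Since $\chi'=(1-\chi^{4})^{5/4}$ and $\chi/s=(1-\chi^{4})^{1/4}$, we have
\begin{equation}\label{eq:chiprop}
\chi^{4}\le1-\chi',\qquad
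0\le2-\chi'-\frac{\chi}{s}\le\frac{9}{4}\chi^{4},\qquad
\chi-s\chi'=\chi^{5}.
\end{equation}
For $\ell>0$, we define
\begin{equation}\label{eq:V}
\cV_{\ell}(\Psi):=\int\ell\chi\Big(\frac{r}{\ell}\Big)P\,dr .
\end{equation}
By \eqref{eq:halfline}, this is a continuous quadratic form on $\cX$, and
\begin{equation}\label{eq:Vbound}
|\cV_{\ell}(\Psi)|\le\ell\Big(\frac{1}{2}\cA+\sqrt{\cM\cD}\Big).
\end{equation}

\begin{proposition}\label{prop:virial}
Let $\Psi$ be a smooth radial solution, and let $\ell(t)$ be a positive $C^{1}$-function on a subinterval of $I_{\max}$ with $|\ell'(t)|\le\frac12$. Then
\begin{equation}\label{eq:localvirial}
\frac{d}{dt}\cV_{\ell(t)}(\Psi(t))
\ge\frac{1}{2}\cA(t)-2\cH-\frac{\cM^{3}}{\ell(t)^{4}}-\frac{c_{0}\cM}{\ell(t)^{2}}-\ell'(t)^{2}\cM .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:virial}]
In this proof, $\chi$ and its derivatives are evaluated at $s=r/\ell(t)$. We multiply \eqref{eq:momentum} by $\ell\chi$ and integrate by parts. No boundary terms occur, since $\chi$, $|U|^{2}$ and $\partial_{r}|U|^{2}$ vanish at $r=0$. By \eqref{eq:chiprop}, we have $\partial_{t}(\ell\chi)=\ell'\chi^{5}$. Hence
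\[
\begin{split}
\frac{d}{dt}\cV_{\ell}
&=-\int\chi'\Big\{2|\partial_{r}U|^{2}+\frac{N^{2}+W^{2}}{2}\Big\}dr
-\int\Big(\chi'+\frac{\chi}{s}\Big)n|U|^{2}\,dr
\\
&\quad+\frac{1}{2\ell^{2}}\int\chi'''|U|^{2}\,dr+\ell'\int\chi^{5}P\,dr .
\end{split}
\]
If $\chi'$ and $\chi/s$ are replaced with $1$, then the first line of the right-hand side equals $\frac12\cA-2\cH$, by \eqref{eq:halfline}. Define $a,b\ge0$ by
\[
a^{2}:=\int\chi^{4}|\partial_{r}U|^{2}\,dr,\qquad b^{2}:=\int\chi^{4}(N^{2}+W^{2})\,dr .
\]
Then \eqref{eq:chiprop} yields
\begin{equation}\label{eq:v1}
\begin{split}
\frac{d}{dt}\cV_{\ell}
&\ge\frac{1}{2}\cA-2\cH-\frac{c_{0}\cM}{\ell^{2}}+2a^{2}+\frac{b^{2}}{2}
\\
&\quad-\frac{9}{4}\int\chi^{4}|n||U|^{2}\,dr-|\ell'|\int\chi^{5}|P|\,dr .
\end{split}
\end{equation}
Since $\chi\le1$ and $|\ell'|\le\frac12$, the last term obeys
\begin{equation}\label{eq:v2}
|\ell'|\int\chi^{5}|P|\,dr
\le|\ell'|\Big(\frac{b^{2}}{2}+\sqrt{\cM}\,a\Big)
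\le\frac{b^{2}}{4}+a^{2}+(\ell')^{2}\cM .
\end{equation}
For the cubic term, we first use the monotonicity of $\chi$ to obtain the weighted radial Sobolev inequality
\[
\chi\Big(\frac{r}{\ell}\Big)^{2}|U(r)|^{2}
\le2\int_{r}^{\infty}\chi\Big(\frac{r'}{\ell}\Big)^{2}|U(r')||\partial_{r}U(r')|\,dr'
\le2\sqrt{\cM}\,a .
\]
Moreover, $\frac94\chi|n|\le|N|/\ell$, because $\chi\le r/\ell$ and $\frac94\le\sqrt{4\pi}$. Therefore
\begin{equation}\label{eq:v3}
\begin{split}
\frac{9}{4}\int\chi^{4}|n||U|^{2}\,dr
&\le\frac{1}{\ell}\int\chi^{3}|N||U|^{2}\,dr
\le\frac{b^{2}}{4}+\frac{1}{\ell^{2}}\int\chi^{2}|U|^{4}\,dr
\\
&\le\frac{b^{2}}{4}+\frac{2\cM^{3/2}a}{\ell^{2}}
\le\frac{b^{2}}{4}+a^{2}+\frac{\cM^{3}}{\ell^{4}} .
\end{split}
\end{equation}
Inserting \eqref{eq:v2} and \eqref{eq:v3} into \eqref{eq:v1}, we arrive at \eqref{eq:localvirial}.
\end{proof}

\section{Ejection lemma}\label{sec:ejection}

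Throughout this section, $\Psi$ is a smooth radial solution satisfying \eqref{eq:Lambda}. By \eqref{eq:control}, \eqref{eq:Vbound} and Proposition \ref{prop:virial}, there exists $K\ge1$, depending only on $\Lambda$, such that
\begin{align}
\label{eq:K1}
|\cV_{\ell(t)}(\Psi(t))|&\le K\ell(t)\{1+\cA(t)\},
\\
\label{eq:K2}
\frac{d}{dt}\cV_{\ell(t)}(\Psi(t))&\ge\frac{1+\cA(t)}{2}-\frac{K}{\ell(t)^{4}}
\end{align}
whenever $0<\ell(t)\le1$ and $|\ell'(t)|\le\frac12$. We fix this $K$. The next lemma shows that $\ell^{3}\cV_{\ell}$ moves away from the level $4K^{2}$ exponentially in the variable $-\log\ell$, once it is above this level.

\begin{lemma}[Ejection lemma]\label{lem:ejection}
Let $t_{0}\in I_{\max}$ and $0<\ell_{0}\le1$. Put $t_{1}:=t_{0}+12K\ell_{0}$ and
\[
\ell(t):=\frac{t_{1}-t}{12K},\qquad z(t):=\ell(t)^{3}\cV_{\ell(t)}(\Psi(t))-4K^{2}.
\]
Then, for $t_{0}\le t<\min\{t_{1},T_{\max}\}$,
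\begin{equation}\label{eq:ejection}
z(t)\ge\Big(\frac{\ell_{0}}{\ell(t)}\Big)^{3}z(t_{0}).
\end{equation}
Moreover, $z(t_{0})>0$ implies $T_{\max}\le t_{1}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:ejection}]
Put $y(t):=\cV_{\ell(t)}(\Psi(t))$. Since $\ell'=-\frac{1}{12K}$, we may use \eqref{eq:K1} and \eqref{eq:K2}, which give
\[
y'\ge\frac{y}{2K\ell}-\frac{K}{\ell^{4}} .
\]
Hence
\[
z'=\ell^{3}y'-\frac{\ell^{2}y}{4K}\ge\frac{\ell^{2}y}{4K}-\frac{K}{\ell}=\frac{z}{4K\ell}.
\]
This says that $(\ell^{3}z)'\ge0$, and \eqref{eq:ejection} follows.

If $T_{\max}>t_{1}$, then $\cA$ is bounded on $[t_{0},t_{1}]$, and \eqref{eq:K1} shows that $z(t)\to-4K^{2}$ as $t\uparrow t_{1}$. By \eqref{eq:ejection}, this is impossible when $z(t_{0})>0$.
\end{proof}

\begin{lemma}\label{lem:boundary}
If $0<\ell\le1$ and $[t-12K\ell,t+12K\ell]\subset I_{\max}$, then
\begin{equation}\label{eq:boundary}
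|\cV_{\ell}(\Psi(t))|\le\frac{4K^{2}}{\ell^{3}} .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:boundary}]
The upper bound on $\cV_{\ell}$ follows from Lemma \ref{lem:ejection} with $t_{0}=t$ and $\ell_{0}=\ell$. The time reversal \eqref{eq:reversal} preserves $\cM$ and $\cH$ and changes the sign of $\cV_{\ell}$. This gives the lower bound.
\end{proof}

\section{Proof of Theorem \ref{thm:average}}\label{sec:average}

The virial inequality controls the time integral of $\cA$. The bound \eqref{eq:var1} is quadratic in $\cA$, so it does not transfer this control to $\cD$. We use instead an equipartition inequality for the wave equation.

\begin{lemma}\label{lem:equi}
Let $\Psi$ be a smooth radial solution and $\delta>0$. Put $R:=(\delta^{-2}-\Delta)^{-1}$ and $\cG(t):=(n(t),R\,\nabla\cdot v(t))_{L^{2}}$. Then
\begin{equation}\label{eq:equi}
|\cG(t)|\le\frac{\delta}{4}\cA(t),
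\qquad
\cG'(t)\le-\cD(t)+\cA(t)+\cH+\frac{\cM^{2}}{\delta^{3}} .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:equi}]
The first inequality follows from $|\xi|/(\delta^{-2}+|\xi|^{2})\le\delta/2$. By \eqref{Z} and $-\Delta R=1-\delta^{-2}R$,
\[
\begin{split}
\cG'
&=-(\nabla\cdot v,R\,\nabla\cdot v)_{L^{2}}+\big(n,(1-\delta^{-2}R)(n+|u|^{2})\big)_{L^{2}}
\\
&\le\cA+\int_{\R^{3}}n|u|^{2}\,dx+\delta^{-2}\|Rn\|_{L^{\infty}}\cM ,
\end{split}
\]
where we used $R\ge0$. The integral equals $\cH-\cD-\frac12\cA$. The kernel $e^{-|x|/\delta}/(4\pi|x|)$ of $R$ has $L^{2}$-norm at most $\sqrt{\delta}$. Hence the last term is at most $\delta^{-3/2}\cM\sqrt{\cA}\le\frac12\cA+\frac12\delta^{-3}\cM^{2}$, and the second inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:average}]
We first prove {\rm (i)}. By the approximation described after Proposition \ref{prop:local}, we may assume that $\Psi$ is smooth. Put $J:=[t_{0}-2\delta,t_{0}+2\delta]$, and take the constant radius $\ell:=\delta/(12K)$. Lemma \ref{lem:boundary} applies at both endpoints of $J$. Integrating \eqref{eq:K2} over $J$, we obtain
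\begin{equation}\label{eq:a1}
\frac{1}{2}\int_{J}\cA(t)\,dt\le\frac{8K^{2}}{\ell^{3}}+\frac{4\delta K}{\ell^{4}}\lesssim_{\Lambda}\delta^{-3}.
\end{equation}
Let $\zeta\colon J\to[0,1]$ be a Lipschitz function which equals $1$ on $[t_{0}-\delta,t_{0}+\delta]$, vanishes at the endpoints of $J$, and satisfies $|\zeta'|\le1/\delta$. Lemma \ref{lem:equi} and integration by parts give
\[
\begin{split}
\int_{J}\zeta\cD\,dt
&\le\int_{J}\zeta'\cG\,dt+\int_{J}\cA\,dt+4\delta\Big(\Lambda+\frac{\Lambda^{2}}{\delta^{3}}\Big)
\\
&\le\frac{5}{4}\int_{J}\cA\,dt+\frac{8\Lambda^{2}}{\delta^{2}} .
\end{split}
\]
Together with \eqref{eq:a1}, this proves \eqref{eq:average}.

Next, we prove {\rm (ii)}. For any constant $\ell>0$, Proposition \ref{prop:virial} and approximation by smooth solutions on $[0,T]$ give
\[
\frac{1}{2T}\int_{0}^{T}\cA(t)\,dt
\le2\cH+\frac{\cM^{3}}{\ell^{4}}+\frac{c_{0}\cM}{\ell^{2}}+\frac{\cV_{\ell}(\Psi(T))-\cV_{\ell}(\Psi(0))}{T}.
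\]
By \eqref{eq:Vbound}, the last term tends to $0$ as $T\to\infty$. Letting then $\ell\to\infty$, we obtain \eqref{eq:longaverage}.
\end{proof}

\section{Proof of Theorem \ref{thm:growth}}\label{sec:growth}

The acoustic energy changes only through the force $\nabla|u|^{2}$. To estimate this force, we need a bound on $u$ in $L_{t}^{2}L_{x}^{\infty}$ with a constant independent of the length of the time interval.

\begin{lemma}\label{lem:localendpoint}
There exists an absolute constant $C_{1}>0$ with the following property. Let $J$ be a compact interval, let $u\in C(J,H^{2})\cap C^{1}(J,L^{2})$ be radial, and put $F:=i\partial_{t}u+\Delta u$. Then, for any $\kappa>0$,
\begin{equation}\label{eq:localendpoint}
\begin{split}
\|u\|_{L_{t}^{2}L_{x}^{\infty}(J)}^{2}
\le C_{1}\Big\{&\kappa\|\nabla u\|_{L_{t}^{2}L_{x}^{2}(J)}^{2}+\frac{1}{\kappa}\|F\|_{L_{t}^{2}L_{x}^{2}(J)}^{2}
\\
&+\max_{t\in J}\|u(t)\|_{L^{2}}\|\nabla u(t)\|_{L^{2}}\Big\}.
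\end{split}
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:localendpoint}]
Write $J=[t_{-},t_{+}]$, and let $\eta>0$. We extend $u$ to a function $f$ on the whole time axis by
\[
f(t):=e^{i(t-t_{\pm})\Delta}e^{-|t-t_{\pm}|(\kappa|\nabla|+\eta)}u(t_{\pm})
\qquad\text{for }\pm(t-t_{\pm})>0 .
\]
Then $f$ is radial and belongs to $L^{2}(\R,H^{2})\cap H^{1}(\R,L^{2})$. On the two half-lines, $(i\partial_{t}+\Delta)f=\mp i(\kappa|\nabla|+\eta)f$. Denoting by $\mathcal{F}$ the unitary Fourier transform in $x$, we have
\[
\begin{split}
&\int_{\pm(t-t_{\pm})>0}\Big\{\kappa\|\nabla f\|_{L^{2}}^{2}+\frac{1}{\kappa}\|(i\partial_{t}+\Delta)f\|_{L^{2}}^{2}\Big\}dt
\\
&\quad=\int_{\R^{3}}\frac{\kappa|\xi|^{2}+\kappa^{-1}(\kappa|\xi|+\eta)^{2}}{2(\kappa|\xi|+\eta)}\,|\mathcal{F}[u(t_{\pm})](\xi)|^{2}\,d\xi
\\
&\quad\le\|u(t_{\pm})\|_{L^{2}}\|\nabla u(t_{\pm})\|_{L^{2}}+\frac{\eta}{2\kappa}\|u(t_{\pm})\|_{L^{2}}^{2}.
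\end{split}
\]
We apply Proposition \ref{prop:endpoint} to $f$, use $ab\le\kappa a^{2}+\kappa^{-1}b^{2}$ on its right-hand side, and let $\eta\downarrow0$. This yields \eqref{eq:localendpoint}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
By approximation, we may assume that $\Psi$ is smooth. For a compact interval $J\subset I_{\max}$, put
\[
B:=\max_{t\in J}\{1+\cA(t)\},\qquad
\theta:=\int_{J}\cD(t)\,dt,\qquad
S:=\|u\|_{L_{t}^{2}L_{x}^{\infty}(J)}^{2}.
\]
Note that $S<\infty$. We have $\|nu\|_{L_{t}^{2}L_{x}^{2}(J)}^{2}\le BS$. By \eqref{eq:control}, we also have $\|u\|_{L^{2}}\|\nabla u\|_{L^{2}}\le C_{2}B$ on $J$, with $C_{2}$ depending only on $\Lambda$. Hence Lemma \ref{lem:localendpoint} with $\kappa=2C_{1}B$ gives
\[
S\le2C_{1}^{2}B\theta+\frac{1}{2}S+C_{1}C_{2}B .
\]
Thus there exists $C_{3}\ge1$, depending only on $\Lambda$, such that
\begin{equation}\label{eq:g1}
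S\le C_{3}B\qquad\text{if }\theta\le1 .
\end{equation}

On the other hand, the last two equations of \eqref{Z} give $\cA'=-2(v,\nabla|u|^{2})_{L^{2}}$, so that
\[
\Big|\frac{d}{dt}\sqrt{1+\cA(t)}\Big|\le\|\nabla|u(t)|^{2}\|_{L^{2}}\le2\|u(t)\|_{L^{\infty}}\sqrt{\cD(t)} .
\]
Assume $\theta\le\theta_{0}:=1/(16C_{3})$. Then the Cauchy--Schwarz inequality and \eqref{eq:g1} show that
\[
\sqrt{B}-\min_{t\in J}\sqrt{1+\cA(t)}\le2\sqrt{S\theta}\le\frac{1}{2}\sqrt{B}.
\]
In other words,
\begin{equation}\label{eq:g2}
\max_{t\in J}\{1+\cA(t)\}\le4\min_{t\in J}\{1+\cA(t)\}
\qquad\text{if }\int_{J}\cD(t)\,dt\le\theta_{0}.
\end{equation}
The interval between $s$ and $t$ can be divided into at most $1+\theta_{0}^{-1}|\int_{s}^{t}\cD\,dt'|$ intervals to which \eqref{eq:g2} applies. This proves \eqref{eq:growth} with $C_{*}(\Lambda)=\theta_{0}^{-1}\log4$.
\end{proof}

\appendix

\section{An endpoint inequality for radial functions}\label{sec:endpoint}

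The inequality below is an inhomogeneous relative of the estimate $\|e^{it\Delta}f\|_{L_{t}^{2}L_{x}^{\infty}}\lesssim\|f\|_{\dot{H}^{1/2}}$. That estimate fails in general and holds for radial $f$; see Guo, Li, Nakanishi and Yan \cite{GLNY}. Our proof is direct. Its last step is a square function argument of the type used by Rubio de Francia \cite{Rubio}.

\begin{proposition}\label{prop:endpoint}
Let $f\in L^{2}(\R,H^{2}(\R^{3}))\cap H^{1}(\R,L^{2}(\R^{3}))$ be radial in $x$, and put $F:=i\partial_{t}f+\Delta f$. Then
\begin{equation}\label{eq:endpoint}
\|f\|_{L_{t}^{2}L_{x}^{\infty}}^{2}\lesssim\|\nabla f\|_{L_{t}^{2}L_{x}^{2}}\|F\|_{L_{t}^{2}L_{x}^{2}} .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:endpoint}]
We take the Fourier transform in time, normalized by
\[
f(x,t)=\frac{1}{\sqrt{2\pi}}\int_{\R}e^{-it\tau}\widehat{f}(x,\tau)\,d\tau .
\]
Then $(\Delta+\tau)\widehat{f}=\widehat{F}$. Truncation in $\tau$ does not increase the right-hand side of \eqref{eq:endpoint}, and $H^{2}\subset L^{\infty}$. Hence we may assume that $\widehat{f}$ vanishes for $\tau$ outside a compact subset of $\R\setminus\{0\}$. Put
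\[
\alpha(\tau):=\|\nabla\widehat{f}(\cdot,\tau)\|_{L^{2}},\qquad
\beta(\tau):=\|\widehat{F}(\cdot,\tau)\|_{L^{2}},\qquad
\gamma(\tau):=\sqrt{\alpha(\tau)\beta(\tau)} .
\]
By Plancherel's theorem, the right-hand side of \eqref{eq:endpoint} equals $\|\alpha\|_{L^{2}}\|\beta\|_{L^{2}}$, which is at least $\|\gamma\|_{L^{2}}^{2}$. We split $f=f^{\flat}+f^{\sharp}$ by restricting $\widehat{f}$ to the set
\[
E:=\{\tau\in\R\colon\tau\alpha(\tau)^{2}\le\beta(\tau)^{2}\}
\]
and to its complement, respectively.

\medskip
\noindent
{\bf Step 1.} We estimate $f^{\flat}$. Pairing the equation for $\widehat{f}$ with $\Delta\widehat{f}$, we find that for $\tau\in E$,
\[
\|\Delta\widehat{f}\|_{L^{2}}^{2}\le\beta\|\Delta\widehat{f}\|_{L^{2}}+\tau\alpha^{2}\le\beta\|\Delta\widehat{f}\|_{L^{2}}+\beta^{2}.
\]
Hence $\|\Delta\widehat{f}\|_{L^{2}}\le2\beta$ on $E$. Agmon's inequality $\|\varphi\|_{L^{\infty}}^{2}\lesssim\|\nabla\varphi\|_{L^{2}}\|\Delta\varphi\|_{L^{2}}$ on $\R^{3}$ then gives
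\begin{equation}\label{eq:e1}
\|f^{\flat}\|_{L_{t}^{2}L_{x}^{\infty}}^{2}
\lesssim\|\nabla f^{\flat}\|_{L_{t}^{2}L_{x}^{2}}\|\Delta f^{\flat}\|_{L_{t}^{2}L_{x}^{2}}
\lesssim\|\alpha\|_{L^{2}}\|\beta\|_{L^{2}} .
\end{equation}

\medskip
\noindent
{\bf Step 2.} We derive pointwise bounds for $\tau\notin E$. In this case, $\tau=\mu^{2}$ with $\mu>0$, and $\beta<\mu\alpha$. Put $g(r):=r\widehat{f}(r,\tau)$ and $G(r):=r\widehat{F}(r,\tau)$. Then $g\in H^{2}(0,\infty)$, $g(0)=0$, and
\[
g''+\mu^{2}g=G,\qquad
\|g'\|_{L^{2}(0,\infty)}=\frac{\alpha}{\sqrt{4\pi}},\qquad
\|G\|_{L^{2}(0,\infty)}=\frac{\beta}{\sqrt{4\pi}}\le\sqrt{\mu}\,\gamma .
\]
The function $|g'|^{2}+\mu^{2}|g|^{2}$ has the derivative $2\Re(\overline{g'}G)$ and vanishes at infinity. Therefore
\begin{equation}\label{eq:e2}
|g'(r)|^{2}+\mu^{2}|g(r)|^{2}\le\gamma^{2}\qquad\text{for all }r\ge0 .
\end{equation}
Integrating the equation for $g$ and using \eqref{eq:e2}, we obtain
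\begin{equation}\label{eq:e3}
|g'(r)-g'(0)|\le\sqrt{r}\,\|G\|_{L^{2}(0,\infty)}+\mu r\gamma\le2\gamma\sqrt{\mu r}
\qquad\text{if }\mu r\le1 .
\end{equation}
Observe that
\[
\widehat{f}(r,\tau)=\frac{1}{r}\int_{0}^{r}g'(r')\,dr',\qquad
\widehat{f}(0,\tau)=g'(0),\qquad
r\partial_{r}\widehat{f}=g'-\widehat{f}.
\]
Thus \eqref{eq:e2} gives $|\widehat{f}|\le\gamma\min\{1,(\mu r)^{-1}\}$ and $|r\partial_{r}\widehat{f}|\le2\gamma$, while \eqref{eq:e3} gives $|\widehat{f}(r,\tau)-\widehat{f}(0,\tau)|\le2\gamma\sqrt{\mu r}$ for $\mu r\le1$. Consequently, the function
\[
h(r,\tau):=\widehat{f}(r,\tau)-e^{-\tau r^{2}}\widehat{f}(0,\tau)
\]
satisfies
\begin{equation}\label{eq:e4}
|h(r,\tau)|\le3\gamma\min\Big\{\mu r,\frac{1}{\mu r}\Big\}^{\frac12},
\qquad
|r\partial_{r}h(r,\tau)|\le3\gamma .
\end{equation}

\medskip
\noindent
{\bf Step 3.} We estimate $f^{\sharp}$. Take $\psi\in C_{c}^{\infty}((\frac12,2))$ such that $\sum_{j\in\mathbb{Z}}\psi(2^{-j}s)=1$ for all $s>0$. Put $h_{j}(r,\tau):=\psi(2^{-j}\sqrt{\tau}\,r)h(r,\tau)$ for $\tau\notin E$, and $h_{j}:=0$ for $\tau\in E$. Let $f_{j}$ be the inverse Fourier transform of $h_{j}$ in $\tau$. For $r>0$, we have
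\begin{equation}\label{eq:e5}
f^{\sharp}(r,t)=\big[e^{-r^{2}|\partial_{t}|}f^{\sharp}(0,\cdot)\big](t)+\sum_{j\in\mathbb{Z}}f_{j}(r,t).
\end{equation}
By our assumption on the support of $\widehat{f}$, the sum is finite for each $r$, and each $f_{j}(\cdot,t)$ is a $C^{1}$-function with compact support in $(0,\infty)$.

The first term in \eqref{eq:e5} is a Poisson integral in $t$. It is dominated, uniformly in $r$, by the Hardy--Littlewood maximal function of $f^{\sharp}(0,\cdot)$. Since $|\widehat{f}(0,\tau)|\le\gamma(\tau)$ for $\tau\notin E$, its norm in $L_{t}^{2}L_{x}^{\infty}$ is $\lesssim\|\gamma\|_{L^{2}}$.

For the other terms, we use
\[
\sup_{r>0}|f_{j}(r,t)|^{2}\le2\int|f_{j}(r,t)|\,|r\partial_{r}f_{j}(r,t)|\,\frac{dr}{r}.
\]
For each $\tau$, the support of $h_{j}(\cdot,\tau)$ has $\frac{dr}{r}$-measure at most $\log4$. On this support, \eqref{eq:e4} gives $|h_{j}|\lesssim2^{-|j|/2}\gamma$ and $|r\partial_{r}h_{j}|\lesssim\gamma$. Hence the Cauchy--Schwarz inequality and Plancherel's theorem yield
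\[
\|f_{j}\|_{L_{t}^{2}L_{x}^{\infty}}^{2}
\le2\Big(\iint|h_{j}|^{2}\,\frac{dr}{r}\,d\tau\Big)^{\frac12}\Big(\iint|r\partial_{r}h_{j}|^{2}\,\frac{dr}{r}\,d\tau\Big)^{\frac12}
\lesssim2^{-\frac{|j|}{2}}\|\gamma\|_{L^{2}}^{2}.
\]
Taking square roots and summing over $j$, we obtain $\|f^{\sharp}\|_{L_{t}^{2}L_{x}^{\infty}}\lesssim\|\gamma\|_{L^{2}}$. This and \eqref{eq:e1} prove \eqref{eq:endpoint}.
\end{proof}

\section{Table of notation}

\begin{center}
\begin{tabular}{|c|c|}
\hline
Symbols & Definition
\\ \hline
$\cM$, $\cH$, $\cD$, $\cA$ & \eqref{eq:MH}, \eqref{eq:DA}
\\
$\cX$ & \eqref{eq:X}
\\
$Q$, $\mathbf{Q}$, $q$, $\mathscr{O}(\mathbf{Q})$ & before \eqref{eq:Q}
\\
$\Lambda$ & \eqref{eq:Lambda}
\\
$U$, $N$, $W$, $P$ & \eqref{eq:UNW}, \eqref{eq:P}
\\
$\chi$, $\cV_{\ell}$ & \eqref{eq:chi}, \eqref{eq:V}
\\
$K$ & \eqref{eq:K1}, \eqref{eq:K2}
\\ \hline
\end{tabular}
\end{center}

\end{document}
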